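# Harnack inequality and ill-posedness for diffusion-convection equations with drift in $L^\infty(L^n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation
$$\partial_tw+\tfrac12\Delta w+b\cdot\nabla w=0$$
in $\mathbb R^n$, $n\ge2$, together with its dual Fokker–Planck equation and the stochastic equation $dX=b(t,X)\,dt+dW$. The drift belongs to $L^\infty(0,T;L^n)$, the endpoint of the Ladyzhenskaya–Prodi–Serrin scale. We assume no smallness, no continuity in time and no condition on the divergence. First, we prove the Harnack inequality, a Hölder estimate and an $L^1$–$L^p$ smoothing estimate, as a priori bounds depending only on $n$ and the endpoint norm. Secondly, we show that the stochastic equation is nevertheless ill posed in this class. For one drift it has no weak solution, and for another uniqueness in law fails.

**Keywords:** critical drift, Harnack inequality, Fokker–Planck equation, weak solutions, non-uniqueness.
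**MSC 2020:** 35K10; 35B45; 35Q84; 60H10.

## 1. Introduction

Diffusion under an irregular drift is the linear mechanism behind many regularity questions in chemotaxis and fluid mechanics. Given $b:\mathbb R\times\mathbb R^n\to\mathbb R^n$ with $n\ge2$, it has three descriptions.

*Kolmogorov equation:*
$$\partial_tw+\tfrac12\Delta w+b\cdot\nabla w=0.\tag{1.1}$$
*Fokker–Planck equation:*
$$\partial_tu-\tfrac12\Delta u+\nabla\cdot(bu)=0.\tag{1.2}$$
*Stochastic equation:*
$$dX_t=b(t,X_t)\,dt+dW_t.\tag{1.3}$$

Reversing time and changing units turns (1.1) into the usual forward diffusion-convection equation. The three problems are invariant under $b\mapsto rb(r^2t,rx)$, and this map preserves the norm of $L^q_t(L^p_x)$ exactly when $n/p+2/q=1$. We study the endpoint $(q,p)=(\infty,n)$, where the norm need not become small on small cylinders.

Concerning (1.1), the local theory for $n/p+2/q\le1$ and $q<\infty$ is classical [1, 11], and the same arguments cover a small endpoint norm. For a large endpoint norm, the Harnack inequality is known under additional structure. One may impose a sign on $\nabla\cdot b$ [14], or take $b$ divergence free, in which case $L^\infty(BMO^{-1})$ suffices [17]. One may also reverse the order of the norms and require $\sup_t|b(t,\cdot)|\in L^n$ [3], which excludes drifts that concentrate along a moving point.

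Concerning (1.3), strong well-posedness for $n/p+2/q<1$ is due to Krylov and Röckner [9]. The critical case was studied in [2], where smallness is required at the endpoint. For $n\ge3$, Krylov [7] treated time-independent drifts in $L^n$, and Röckner and Zhao [16] treated the critical line with $q<\infty$ and the class $C([0,T];L^n)$. Weak solutions also exist when $\sup_t|b|\in L^n$ [8], and for form-bounded drifts below a threshold [6]. For a general element of $L^\infty(L^n)$, that threshold amounts to a restriction on the norm. To our knowledge, both the Harnack inequality and the well-posedness of (1.3) have remained open for arbitrary $b\in L^\infty(L^n)$.

Another point of the critical line appears in the work of Guillén-González, Mallea-Zepeda, Rodríguez-Bellido and Villamizar-Roa [4]. Their regularity criterion for a three-dimensional chemo-repulsion system rests on a linear estimate for drifts in $L^5_{t,x}$ [4, Lemma A.1]. They keep the drift inside the operator, bound it by the Hölder inequality with scale-invariant exponents, and transfer information by duality. We seek linear estimates at the endpoint. The Gronwall lemma that closes their estimate is no longer available, and we argue by an induction on scales.

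Our contributions are the following:

- We prove that the solutions of (1.2) gain integrability, with constants depending only on $n$ and the endpoint norm.
- We prove the Harnack inequality and a Hölder estimate for (1.1), with the same dependence.
- We construct a drift in $L^\infty(L^n)$ for which (1.3) has no weak solution, whatever the initial law.
- We construct another one for which (1.3) has two weak solutions with different laws. It also shows that the Harnack inequality has to be stated as an a priori estimate.

Section 2 states the results. Section 3 begins with some formal computations and then proves the estimates. Section 4 contains the counterexamples, and two auxiliary lemmas are proved in an appendix.

## 2. Main contributions

### 2.1. Basic notation

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $Q_r=(0,r^2)\times B_r$, and $|E|$ for Lebesgue measure. Drifts are Borel functions, extended by zero outside their domain, and
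$$\|b\|=\operatorname*{ess\,sup}_t\|b(t,\cdot)\|_{L^n}.$$
The constants $C,c>0$ depend only on $n$ and on a bound $N$ for $\|b\|$.

For bounded $b$, equation (1.3) has a solution that is unique in law and strong Markov [5]. We denote by $\mathbb P_{t,x}$ its law when $X_t=x$, and by $\mathbb W_{t,x}$ the law for $b=0$. We set $S_\tau=e^{\tau\Delta/2}$.

A weak solution of (1.1) is a locally bounded distributional solution with $\nabla w\in L^2_{loc}$. If $b$ is bounded, then $w$ is continuous and $\partial_tw,D^2w\in L^p_{loc}$ for all $p<\infty$. By the Itô–Krylov formula, $w(s,X_s)$ is then a martingale until it leaves a compact subset of the domain.

### 2.2. Results on a priori estimates

In the next two theorems $b$ is bounded, but no constant depends on $\sup|b|$.

**Theorem 2.1 (Non-concentration).** *Let $b$ be bounded, with $\|b\|\le N$. There is $\alpha=\alpha(n,N)\in(0,1)$ such that*
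$$\mathbb P_{t,x}(X_{t+\tau}\in E)\le C\big(|E|\,\tau^{-n/2}\big)^\alpha\tag{2.1}$$
*for all $t$, $x$, $\tau>0$ and all Borel sets $E$. Consequently, for $1<p<1/(1-\alpha)$, the solutions of the Cauchy problem for (1.2) satisfy*
$$\|u(\tau)\|_{L^p}\le C_p\,\tau^{-\frac n2(1-\frac1p)}\|u(0)\|_{L^1}.$$

**Theorem 2.2 (Harnack inequality and Hölder estimate).** *Let $b$ be bounded, with $\|b\|\le N$, and let $w$ be a weak solution of (1.1) in $Q_{2R}$. If $w\ge0$, then*
$$\sup_{(2R^2,3R^2)\times B_R}w\le C\inf_{Q_R}w.\tag{2.2}$$
*Moreover, there is $\beta=\beta(n,N)>0$ such that, for $w$ of any sign and $r\le R$,*
$$\operatorname*{osc}_{Q_r}w\le C(r/R)^\beta\operatorname*{osc}_{Q_{2R}}w.\tag{2.3}$$

**Corollary 2.3 (Unbounded drifts).** *Let $\|b\|\le N$ and $\varphi\in C_c^\infty(\mathbb R^n)$. Let $b_k\to b$ in $L^2_{loc}$, with each $b_k$ bounded and $\|b_k\|\le N$. Then a subsequence of the corresponding bounded solutions with $w_k(T)=\varphi$ converges locally uniformly in $\{t<T\}$. The limit is a locally Hölder continuous weak solution of (1.1) with $w(T)=\varphi$ and $\inf\varphi\le w\le\sup\varphi$. It obeys the estimates of Theorem 2.2.*

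One may always take $b_k=b\,1_{\{|b|\le k\}}$. Theorem 2.1 is proved in Subsection 3.2, and the other two statements in Subsection 3.4.

### 2.3. Results on ill-posedness

**Definition 2.4 (Weak solutions).** A weak solution of (1.3) on $[0,1]$ consists of a filtration $(\mathcal F_t)$, an $(\mathcal F_t)$-Brownian motion $W$ and a continuous adapted process $X$. Almost surely, $\int_0^1|b(t,X_t)|\,dt<\infty$ and (1.3) holds in integral form.

**Theorem 2.5 (Ill-posedness).** *Let $n\ge2$.*

1. *There is a compactly supported $b\in L^\infty(0,1;L^n)$ such that (1.3) has no weak solution on $[0,1]$, for any initial law.*
2. *There is a compactly supported $b\in L^\infty(0,1;L^n)\cap L^1(0,1;L^\infty)$ such that (1.3) has two weak solutions with $X_0=0$ and different laws.*

The proof occupies Section 4.

**Remark 2.1.** The restriction to limits of approximations in Corollary 2.3 cannot be dropped. For the drift of Theorem 2.5(2), some continuous weak solutions of (1.1) violate the maximum principle (Remark 4.1).

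## 3. A priori estimates

By approximation, it suffices to prove (2.1) and Proposition 3.1 below for $b\in C_c^\infty(\mathbb R^{n+1})$. Indeed, truncation and mollification do not increase $\|b\|$. Under bounded a.e. convergence of the drifts, the Girsanov densities converge in $L^1$ on bounded time intervals.

### 3.1. Formal computations

Test (1.2) by $u^{m-1}$ and put $z=u^{m/2}$. The convection term is bounded by a multiple of
$$\|b\|_{L^p}\|z\|_{L^2}^{1-n/p}\|\nabla z\|_{L^2}^{1+n/p}.$$
For $p>n$ the Young and Gronwall inequalities apply, as in [4]. For $p=n$ the term can only be absorbed, which requires a small norm.

We measure the drift instead through the potential
$$H_T(t,\cdot)=\int_t^TS_{s-t}\big(|b(s,\cdot)|^2\big)\,ds,\qquad H=H_1.$$
By Lemma A.1, an event that is likely for Brownian motion has probability at least $e^{-C(1+H)}$ for (1.3). We estimate $H$ by duality. If $u$ solves the heat equation with zero initial datum and source $f\ge0$, then
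$$\iint fH=\iint|b|^2u\le N^2\int_0^1\|u(s)\|_{L^{n/(n-2)}}\,ds,\tag{3.1}$$
where $n/(n-2)=\infty$ if $n=2$. Consider three sources of unit mass, smoothed at a small scale $\rho$.

1. For a point source, the last integral is of order $\log(1/\rho)$. This gives only a lower bound $\rho^{CN^2}$ for probabilities.
2. For a source spread evenly in time and $n\ge3$, it is $O\big((\log(1/\rho))^{1-2/n}\big)$.
3. For a source spread along a curve at a fixed time, it is bounded.

A particle that lives for a unit time, or travels a unit distance, has at least $c/\rho$ opportunities to spread out at scale $\rho$. In cases 2 and 3 this gain exceeds the loss $e^{-CH}$. A lower bound at scale $\rho$ therefore reproduces itself at scale $1$.

### 3.2. Non-concentration (Proof of Theorem 2.1)

*Step 1: Most times are good.*

Let $|E|\le1$ and $h(t,x)=\mathbb P_{t,x}(X_1\notin E)$. We claim that, for some $\rho=\rho(n,N)\le1/16$, the set
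$$\mathcal T=\big\{t\in(0,\tfrac12):\ |\{h(t,\cdot)<\rho\}|\le\rho^n\big\}$$
has measure at least $1/4$.

For $t\le1/2$ we have $\mathbb W_{t,x}(X_1\in E)\le\pi^{-n/2}<1/2$. Hence (A.2) gives
$$h\ge e^{-2(1+H)}\qquad\text{for }t\le1/2.\tag{3.2}$$

*Case $n\ge3$.* Put $\Lambda=\frac12\log(1/\rho)-1$ and $F_t=\{H(t,\cdot)>\Lambda\}$. This set has finite measure by (A.3). If $t\in(0,\frac12)\setminus\mathcal T$, then $|F_t|>\rho^n$ by (3.2). Let $f(t,\cdot)=1_{F_t}/|F_t|$ for these $t$, and $f=0$ otherwise. Then
$$u(s)=\int_0^sS_{s-t}f(t)\,dt$$
satisfies, for $s\le1$,
$$\|u(s)\|_{L^1}\le1,\qquad\|u(s)\|_{L^\infty}\le\int_0^\infty\min\{\rho^{-n},\tau^{-n/2}\}\,d\tau\le C\rho^{2-n}.$$

Given $a>0$, split the integral defining $u(s)$ at $s-t=a$. The recent part has $L^1$ norm at most $a$, and the older part is bounded by $Ca^{1-n/2}$. Choosing $a$ so that this bound equals $\mu/2$, we find
$$|\{u(s)>\mu\}|\le C\mu^{-q},\qquad q=\frac n{n-2}.$$
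We use the $L^1$ bound for $\mu<1$ and this estimate for $1<\mu<C\rho^{2-n}$. The result is $\|u(s)\|_{L^q}^q\le C\log(1/\rho)$. By (3.1),
$$\Lambda\,\big|(0,\tfrac12)\setminus\mathcal T\big|\le\iint fH\le C\big(\log(1/\rho)\big)^{1-2/n},$$
which proves the claim for small $\rho$.

*Case $n=2$.* Here we use Moser's logarithmic estimate [12]. The function $\ell=-\log h$ solves
$$\partial_t\ell=-\tfrac12\Delta\ell+\tfrac12|\nabla\ell|^2-b\cdot\nabla\ell.$$
Let $f=(\ell-2)_+$. For $t\le1/2$, (3.2) and (A.3) give $\|f(t)\|_{L^1}\le2N^2$. Moreover, $f$ has compact support in $x$, because $h\ge\frac12-\frac12H^{1/2}$ by (A.1) and $H\to0$ at infinity. Testing by smooth nondecreasing approximations of $1_{\{\ell>2\}}$, we obtain
$$\frac d{dt}\int f\ge\frac14\int|\nabla f|^2-N^2.$$
Thus $\int_0^{1/2}\|\nabla f\|_{L^2}^2\,dt\le10N^2$, and so $\|f(t)\|_{H^1}\le C$ on a set of times of measure at least $1/4$. At those times Trudinger's inequality [18] gives
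$$|\{f(t)>\Lambda\}|\le Ce^{-c\Lambda^2}\qquad\text{for }\Lambda\ge1.$$
For $\Lambda=\log(1/\rho)-2$ and small $\rho$, the right side is at most $\rho^2$. This proves the claim.

*Step 2: Induction on scales.*

Define
$$g(r)=\inf\big\{\mathbb P_{t,x}(X_{t+r^2}\notin E):\ t\in\mathbb R,\ x\in\mathbb R^n,\ |E|\le r^n\big\}.$$
We show that
$$g(r)\ge\min\{\rho/2,\ g(\rho r)\}.\tag{3.3}$$
By scaling and translation we may take $r=1$ and $t=0$. Let $h$ be as in Step 1 and $\underline h(t)=\inf_xh(t,x)$. By the Markov property, $\underline h$ is nonincreasing.

If $\underline h(0)\ge\rho/2$, there is nothing to prove. Otherwise $\underline h<\rho/2$ on $[0,1]$. Let $t\in\mathcal T$ with $t\ge\rho^2$. A particle starting at time $t-\rho^2$ avoids the set $\{h(t,\cdot)<\rho\}$ at time $t$ with probability at least $g(\rho)$. Therefore
$$\underline h(t-\rho^2)\ge\underline h(t)+g(\rho)\big(\rho-\underline h(t)\big)\ge\underline h(t)+\tfrac\rho2\,g(\rho).$$
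Averaging over $\theta\in[0,\rho^2)$, we find a $\theta$ such that at least $1/(8\rho^2)$ of the times $\theta+j\rho^2$, $j\ge1$, lie in $\mathcal T$. Adding the increments gives $\underline h(0)\ge g(\rho)/(16\rho)\ge g(\rho)$. This proves (3.3).

If $r\sup|b|\le1$, then (A.2) gives $g(r)\ge e^{-4}$. Iterating (3.3) down to such a scale, we conclude that
$$g(r)\ge\gamma_1:=\min\{\rho/2,\,e^{-4}\}\qquad\text{for all }r>0.\tag{3.4}$$

*Step 3: The power law.*

Fix $T$ and $E$ with $0<|E|<\infty$, and let $\psi(\tau,x)=\mathbb P_{T-\tau,x}(X_T\in E)$. If $\psi(\tau,\cdot)\le M$ and $\tau'>\tau$, then (A.1), (A.3) and the Markov property give
$$\|\psi(\tau')\|_{L^n}\le\|\psi(\tau)\|_{L^n}+\tfrac12MN\sqrt{\tau'-\tau}.\tag{3.5}$$
Set
$$C_0=1+N,\qquad L^2=1+4C_0^2,\qquad\tau_j=L^{2j}|E|^{2/n},\qquad M_j=(1-\gamma_1/2)^j.$$
We prove by induction that
$$\psi(\tau_j,\cdot)\le M_j,\qquad\|\psi(\tau_j)\|_{L^n}\le C_0M_j\sqrt{\tau_j}.$$
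For $j=0$ this follows from (3.5) with $\tau=0$. If it holds for $j$, then
$$|\{\psi(\tau_j)>M_j/2\}|\le(2C_0\sqrt{\tau_j})^n=(\tau_{j+1}-\tau_j)^{n/2},$$
so (3.4) yields $\psi(\tau_{j+1},\cdot)\le M_{j+1}$. Also, by (3.5),
$$\|\psi(\tau_{j+1})\|_{L^n}\le M_j\sqrt{\tau_{j+1}}\Big(\frac{C_0}L+\frac N2\Big)\le\frac{C_0}2M_j\sqrt{\tau_{j+1}}\le C_0M_{j+1}\sqrt{\tau_{j+1}}.$$
Since $\sup_x\psi$ is nonincreasing in $\tau$, we obtain (2.1) with $\alpha=-\log(1-\gamma_1/2)/(n\log L)$.

Finally, let $k$ be a transition density over a unit time. Taking $E=\{k>\mu\}$ in (2.1) gives $|\{k>\mu\}|\le C\mu^{-1/(1-\alpha)}$. As $\|k\|_{L^1}=1$, the density is bounded in $L^p$ for $1<p<1/(1-\alpha)$. Scaling and Minkowski's inequality give the estimate for (1.2). ∎

### 3.3. A localized lower bound

Theorem 2.1 does not say where the particle is. We now exclude the possibility that a concentrated drift carries it quickly over a long distance.

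**Proposition 3.1.** *Let $b$ be bounded, with $\|b\|\le N$. There is $\gamma=\gamma(n,N)>0$ with the following property. If $r>0$, $s\in[r^2/2,r^2]$ and $G\subset B_r(x)$ is a Borel set with $|G|\ge\frac12\,3^{-n}|B_r|$, then*
$$\mathbb P_{t,x}\big(X_{t+s}\in G\ \text{ and }\ X_{t'}\in B_{2r}(x)\text{ for all }t'\in[t,t+s]\big)\ge\gamma.$$

*Proof.* Let $g(r)$ now denote the infimum of these probabilities at scale $r$. We will find $\rho\in(0,1/6)$ and $c_1>0$, depending only on $n$ and $N$, such that
$$g(r)\ge\min\{c_1,\ g(\rho r)\}.\tag{3.6}$$

We may take $r=1$ and $(t,x)=(0,0)$. Let $h(t,y)$ be the $\mathbb P_{t,y}$-probability that the path stays in $B_2$ during $[t,s]$ and that $X_s\in G$. For $t\le1/4$ and $|y|\le3/2$, this event has $\mathbb W_{t,y}$-probability at least $a=a(n)>0$, by positivity of the Dirichlet heat kernel. Thus (A.2) gives
$$h(t,y)\ge e^{-(1+H(t,y))/a}\qquad\text{for }0\le t\le\t1/4,\ |y|\le\tfrac32.\tag{3.7}$$

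Let $m=\lfloor1/(3\rho)\rfloor$ and $r_i=3i\rho$ for $1\le i\le m$. Let $\sigma_i$ be the first time at which $|X|=r_i$, and put $\tau=\rho^2/2$.

*Step 1: Most spheres are good.*

Let $\overline H(y)$ be the mean of $H(\rho^2,\cdot)$ over $B_\rho(y)$, and let $y_i$ maximize $\overline H$ on $\partial B_{r_i}$. The probability density
$$\nu=\frac1m\sum_{i=1}^m\frac{1_{B_\rho(y_i)}}{|B_\rho|}$$
gives mass at most $CR$ to every ball of radius $R$, since the radii $r_i$ are $3\rho$ apart. Hence $\|S_t\nu\|_{L^\infty}\le Ct^{-(n-1)/2}$. By interpolation with $L^1$,
$$\|S_t\nu\|_{L^{n/(n-2)}}\le Ct^{-1+1/n}.$$
This is integrable in time, so duality as in (3.1) yields
$$\frac1m\sum_i\overline H(y_i)=\int_{\rho^2}^1\!\int|b(t)|^2\,S_{t-\rho^2}\nu\,dx\,dt\le C_1,$$
with $C_1$ independent of $\rho$.

Call $i$ *good* if $\overline H(y_i)\le2C_1$. At least $m/2$ indices are good. If $i$ is good and $|y|=r_i$, the set
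$$G_y=\{z\in B_\rho(y):\ H(\rho^2,z)\le4C_1\}$$
fills at least half of $B_\rho(y)$. By (3.7), on $G_y$ we have
$$h(\rho^2,\cdot)\ge\lambda:=e^{-(1+4C_1)/a}.$$
We now fix $\rho$ so small that $m\lambda\ge4$.

*Step 2: The case $\mathbb P_{0,0}(\sigma_m\le\tau)\ge1/2$.*

For each good $i$ consider the event
$$A_i=\big\{\sigma_i\le\tau,\quad|X_t-X_{\sigma_i}|<2\rho\ \text{ on }[\sigma_i,\rho^2],\quad X_{\rho^2}\in G_{X_{\sigma_i}}\big\}.$$
When $\sigma_i\le\tau$, the remaining time $\rho^2-\sigma_i$ lies in $[\rho^2/2,\rho^2]$. The strong Markov property therefore gives $\mathbb P_{0,0}(A_i)\ge g(\rho)/2$.

On $A_i$, the maximum of $|X|$ over $[0,\rho^2]$ belongs to $[r_i,r_i+2\rho)$. So these events are disjoint, and on each of them the path has not left $B_2$. Consequently
$$h(0,0)\ge\lambda\sum_{i\text{ good}}\mathbb P_{0,0}(A_i)\ge\frac{m\lambda}4\,g(\rho)\ge g(\rho).$$

*Step 3: The case $\mathbb P_{0,0}(\sigma_m\le\tau)<1/2$.*

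By (A.3), the set $E=\{H(\tau,\cdot)>\Lambda\}$ has measure at most $(N^2/\Lambda)^{n/2}$. By Theorem 2.1 we can fix $\Lambda=\Lambda(n,N)$ so that $\mathbb P_{0,0}(X_\tau\in E)\le1/4$. With probability at least $1/4$, the path then stays in $B_1$ up to time $\tau$ and $X_\tau\notin E$. By (3.7),
$$h(0,0)\ge c_1:=\tfrac14e^{-(1+\Lambda)/a}.$$

This proves (3.6). If $r\sup|b|\le1$, then $g(r)\ge e^{-2/a}$ by (A.2). Iterating (3.6), we obtain the result with $\gamma=\min\{c_1,e^{-2/a}\}$. ∎

### 3.4. The Harnack inequality (Proofs of Theorem 2.2 and Corollary 2.3)

Let $w\ge0$ solve (1.1) near $[t,t+s]\times\overline B_{2r}(x)$, with $s$ and $G$ as in Proposition 3.1. Optional stopping gives the growth lemma
$$w(t,x)\ge\gamma\inf_Gw(t+s,\cdot).\tag{3.8}$$
The passage from such a lemma to (2.2) is classical (compare [10]), and we give the details. Take $R=1$ and fix $(t_0,x_0)\in Q_1$. It suffices to bound $w$ on $(2,3)\times B_1$ when $w(t_0,x_0)\le1$. Put $D=[2,7/2]\times\overline B_{3/2}$ and $r_0=1/100$.

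*Step 1: Propagation of positivity.*

Suppose that $(t,y)\in D$, $r\le r_0$, and $w(t,\cdot)\ge\mu$ on half of $B_r(y)$. We claim that
$$\mu\le C_2r^{-\kappa}\tag{3.9}$$
for some $C_2,\kappa>0$ depending only on $n$ and $N$.

By (3.8) with radius $3r$, we have $w\ge\gamma\mu$ on $[t-9r^2,t-\frac92r^2]\times B_{2r}(y)$. We repeat this, doubling the radius, until it reaches some $r'\in(r_0/2,r_0]$. This takes at most $\log_2(1/r)$ steps and a time less than $1/2$.

We then continue with the fixed radius $r'$. Each step uses a time in $[\frac92r'^2,9r'^2]$ and may move the center by $r'$. In a bounded number of steps we arrive exactly at $(t_0,x_0)$. Every step costs a factor $\gamma$, which proves (3.9).

*Step 2: Conclusion.*

Let $M=w(t,y)>0$. Suppose that $r\le r_0$, that $(t+r^2,y)\in D$, and that
$$w\le(1+\gamma/2)M\qquad\text{on }[t,t+r^2]\times\overline B_{2r}(y).$$
Then $w(t+r^2,\cdot)>M/2$ on half of $B_r(y)$. Otherwise (3.8), applied to $(1+\gamma/2)M-w$, would give $\gamma M/2\ge\gamma(1+\gamma)M/2$. By (3.9), it follows that $M\le2C_2r^{-\kappa}$.

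Hence, for $r=(3C_2/M)^{1/\kappa}$, this cylinder contains a point where $w>(1+\gamma/2)M$. Start at a point of $(2,3)\times B_1$ and repeat. The radii decrease geometrically. If the first value exceeds a constant depending only on $n$ and $N$, all the points remain in $D$, while the values of $w$ tend to infinity. This contradicts continuity and proves (2.2).

Applying (2.2) to $\sup_{Q_{2r}}w-w$ and to $w-\inf_{Q_{2r}}w$ gives $\operatorname{osc}_{Q_r}w\le(1-1/C)\operatorname{osc}_{Q_{2r}}w$. Iteration yields (2.3). ∎

For Corollary 2.3, the maximum principle and (2.3) make $(w_k)$ locally equicontinuous in $\{t<T\}$. Testing by $w_k\zeta(x)^2$, with $\zeta\in C_c^\infty$, bounds $\nabla w_k$ in $L^2_{loc}$ up to time $T$, because $b_k$ is bounded in $L^2_{loc}$. Along a subsequence, $b_k\cdot\nabla w_k\to b\cdot\nabla w$ in distributions. The weak formulation, the final datum and the estimates all pass to the limit. ∎

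## 4. Counterexamples (Proof of Theorem 2.5)

We work with
$$dX=b(t,X)\,dt+\varepsilon\,dW\tag{4.1}$$
for a small fixed $\varepsilon>0$. The process $X/\varepsilon$ solves (1.3) with drift $\varepsilon^{-1}b(t,\varepsilon x)$, which belongs to the same spaces as $b$.

### 4.1. Self-similar drifts

Let $\mathcal A$ be a finite subset of the segment $[-e_1,e_1]$, and let $\pi_{\mathcal A}(x)$ be a point of $\mathcal A$ nearest to $x$. Define
$$F_{\mathcal A}(x)=-\kappa\,\big(x-\pi_{\mathcal A}(x)\big)\,1_{B_4}(x).$$
By Lemma A.2, this field sends the particle close to a point of $\mathcal A$ with high probability.

Fix $\lambda\le1/16$, an integer $K$ with $K\lambda^2\le1/2$, points $c_1,\dots,c_K\in B_{1/2}$, and sets $\mathcal A_0,\dots,\mathcal A_K$ as above. Split $[0,1)$ into consecutive intervals
$$J_0,\ I_1,\ J_1,\ \dots,\ I_K,\ J_K,$$
where $I_j=[t_j,t_j+\lambda^2)$ and the *gaps* $J_j$ have equal length. For a drift $a$ that vanishes outside $[0,1)\times B_4$, set
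$$(\mathcal Ra)(t,x)=\begin{cases}F_{\mathcal A_j}(x),&t\in J_j,\\[1mm]\lambda^{-1}a\big(\frac{t-t_j}{\lambda^2},\frac{x-c_j}\lambda\big),&t\in I_j.\end{cases}$$
Again $\mathcal Ra$ vanishes outside $[0,1)\times B_4$. By the scale invariance of the norm,
$$\|\mathcal Ra\|\le\max\big\{\|a\|,\ \max_j\|F_{\mathcal A_j}\|_{L^n}\big\}.$$

The drift $\mathcal R^ka$ does not depend on $a$ outside a set of times $\mathcal C_k$, made of $K^k$ intervals of length $\lambda^{2k}$. These sets decrease to a null set. The iterates therefore define a drift $b\in L^\infty(0,1;L^n)$ with $\mathcal Rb=b$, taken to be zero on $\bigcap_k\mathcal C_k$.

If $X$ solves (4.1) with drift $\mathcal Ra$, then
$$X^{(j)}_s=\lambda^{-1}\big(X_{t_j+\lambda^2s}-c_j\big)$$
solves (4.1) with drift $a$ and the same $\varepsilon$. Moreover,
$$\int_{I_j}|\mathcal Ra(t,X_t)|\,dt=\lambda\int_0^1|a(s,X^{(j)}_s)|\,ds.\tag{4.2}$$

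Put $\eta=\lambda/4$, and let $\mathcal G$ be the event on which both of the following hold:

- $\varepsilon|W_t-W_s|\le\eta$ for all $s,t\in[0,1]$;
- the conclusion of Lemma A.2 holds on every gap $J_j$ that the particle begins in $\overline B_2$.

Choosing first $\kappa$ large and then $\varepsilon$ small, we ensure
$$\mathbb P(\mathcal G^c\mid\mathcal F_0)\le1/24\tag{4.3}$$
for every $a$ and every weak solution.

During $I_j$ the drift vanishes outside $B_{4\lambda}(c_j)$. Hence, on $\mathcal G$ and for $t\in\overline I_j$,
$$\begin{aligned}|X_{t_j}-c_j|\le4\lambda&\ \Longrightarrow\ |X_t-c_j|\le4\lambda+\eta,\\|X_{t_j}-c_j|>4\lambda+\eta&\ \Longrightarrow\ |X_t-X_{t_j}|\le\eta.\end{aligned}\tag{4.4}$$

### 4.2. Non-existence of weak solutions

Take $\lambda=1/16$, $K=64$ and all $c_j=0$. Let $\mathcal A_j=\{0\}$ for $j<K$, and $\mathcal A_K=\{e_1\}$. We prove by induction on $k\ge0$ that every weak solution satisfies
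$$\mathbb P\Big(\int_0^1|b(t,X_t)|\,dt\ge2^{k-1}\ \Big|\ \mathcal F_0\Big)\ge\frac34\qquad\text{on }\{|X_0|\le1\}.\tag{4.5}$$

On $\mathcal G\cap\{|X_0|\le1\}$, (4.4) and Lemma A.2 give $|X_{t_j}|\le\eta$ for all $j$. During the last gap the particle moves from $B_{5\lambda}$ to $\overline B_\eta(e_1)$, and the noise contributes at most $\eta$. So $\int_0^1|b|\,dt\ge1-6\lambda>1/2$, which proves the case $k=0$.

Assume (4.5) for some $k$. Let $\xi_j$ be the indicator of the event
$$\Big\{|X_{t_j}|\le\lambda,\quad\int_{I_j}|b(t,X_t)|\,dt<\lambda2^{k-1}\Big\}.$$
By (4.2) and the induction hypothesis applied to $X^{(j)}$, we have $\mathbb E[\xi_j\mid\mathcal F_{t_j}]\le1/4$. The variables $\xi_j-\mathbb E[\xi_j\mid\mathcal F_{t_j}]$ are martingale differences with variance at most $1/4$. Chebyshev's inequality gives
$$\mathbb P\Big(\sum_j\xi_j\ge32\ \Big|\ \mathcal F_0\Big)\le\frac{16}{16^2}=\frac1{16}.$$
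On $\mathcal G\cap\{|X_0|\le1\}\cap\{\sum_j\xi_j<32\}$ we have $\int_0^1|b|\,dt\ge32\lambda\,2^{k-1}=2^k$. Together with (4.3), this proves (4.5) for $k+1$.

Now suppose that a weak solution exists, with any initial law. The drift is bounded on $J_0$, so $\mathbb P(|X_{t_1}|\le\lambda)>0$ by Girsanov's theorem. Apply (4.5) to $X^{(1)}$ and let $k\to\infty$. Then $\int_{I_1}|b|\,dt=\infty$ with positive probability, contrary to Definition 2.4. ∎

### 4.3. Non-uniqueness in law

The next drift takes a majority vote among rescaled copies of itself, so that a choice made at arbitrarily small scales survives the noise. Error correction by iterated majority is von Neumann's idea [15]. Non-uniqueness through coefficients with structure at all scales goes back, for elliptic equations, to Nadirashvili [13].

Take $\lambda=1/100$, $K=4$ and $\ell=10\lambda$. Identifying $x_1e_1$ with $x_1$, set
$$(c_1,c_2,c_3,c_4)=(0,\ \ell,\ -\ell,\ 0),$$
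$$\mathcal A_0=\{0\},\quad\mathcal A_1=\{-\ell,\ell\},\quad\mathcal A_2=\{-\ell,0,2\ell\},\quad\mathcal A_3=\{-2\ell,0,2\ell\},\quad\mathcal A_4=\{-1,1\}.$$
For a bounded drift $a$ and a sign $s\in\{-1,1\}$, define
$$p_s(a)=\sup_{|x|\le1}\mathbb P\big(|X_1-se_1|>\tfrac12\big),$$
where $X$ solves (4.1) with drift $a$ and $X_0=x$.

*Step 1: The majority recursion.*

Consider the solution with drift $\mathcal Ra$ and $|X_0|\le1$. Call $I_j$ *used* if $|X^{(j)}_0|\le1$, and say that a used interval *fails* if $|X^{(j)}_1-se_1|>1/2$.

On $\mathcal G$, the particle ends each gap $J_j$ within $\eta$ of a point of $\mathcal A_j$, which we call its *position*. For $j=1,2,3$, (4.4) and Lemma A.2 give three rules:

- if the position before $I_j$ is not $c_j$, it is unchanged after $J_j$;
- if it is $c_j$, then $I_j$ is used, and the new position is $c_j+\ell$ or $c_j-\ell$;
- if moreover $I_j$ does not fail, the new position is $c_j+s\ell$.

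Before $I_4$ the position is therefore $0$ or $\pm2\ell$. From $\pm2\ell$ the final position is $\pm1$. From $0$ the interval $I_4$ is used, and the final position is $s$ unless $I_4$ fails.

Thus two equal steps decide the final sign, while two opposite steps leave the decision to $I_4$. The final position is $s$ unless at least two used intervals fail. By the Markov property, two given intervals are both used and both fail with probability at most $p_s(a)^2$. With (4.3), we obtain
$$p_s(\mathcal Ra)\le\tfrac1{24}+6\,p_s(a)^2.$$
In particular, $p_s(a)\le1/12$ implies $p_s(\mathcal Ra)\le1/12$.

Let $a^s=F_{\{se_1\}}$ on $[0,1)$. By Lemma A.2, the choice of $\kappa$ and $\varepsilon$ can also ensure $p_s(a^s)\le1/12$. The bounded drifts $b_k^s=\mathcal R^ka^s$ then satisfy
$$p_s(b_k^s)\le1/12\qquad\text{for all }k.\tag{4.6}$$

*Step 2: Passage to the limit.*

Put $\mathcal C_0=[0,1)$. The drifts $b$ and $b_k^s$ are all dominated by the function $G(t)$ equal to $5\kappa\lambda^{-j}$ on $\mathcal C_j\setminus\mathcal C_{j+1}$, and
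$$\int_0^1G\,dt\le5\kappa\sum_{j\ge0}(4\lambda)^j<\infty.$$
In particular, $b\in L^1(0,1;L^\infty)$.

Let $(X^k,W)$ solve (4.1) with drift $b_k^s$ and $X^k_0=0$. The bound by $G$ makes these pairs tight. In any limit $(X,W)$, the process $W$ is a Brownian motion for the joint filtration, and $X-\varepsilon W$ is absolutely continuous.

Let $J$ be a gap of any generation. For large $k$, we have $b_k^s=b$ on $J$. There $b$ is bounded, and it is continuous away from finitely many hyperplanes and a sphere. By Girsanov's theorem on $J$, the expected time that $X^k$ spends near these surfaces is small, uniformly in $k$. Hence $\int b(t,X^k_t)\,dt$ passes to the limit on subintervals of $J$.

The gaps have full measure, so $X$ is a weak solution of (4.1) with drift $b$. By (4.6),
$$\mathbb P\big(|X_1-se_1|\le\tfrac12\big)\ge\tfrac{11}{12}.$$
The choices $s=1$ and $s=-1$ give two different laws. ∎

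**Remark 4.1.** The norms $\|b_k^s\|$ are bounded, and $b_k^s\to b$ in $L^2$ because $|\mathcal C_k|\to0$. Choose $\varphi\in C_c^\infty$ with $0\le\varphi\le1$, equal to $1$ on $\overline B_{1/2}(e_1)$ and to $0$ on $\overline B_{1/2}(-e_1)$. After rescaling by $\varepsilon$, Corollary 2.3 gives two locally Hölder continuous weak solutions $w^\pm$ of (1.1), with the same drift and the same final datum. They satisfy $w^+(0,0)\ge11/12$ and $w^-(0,0)\le1/12$. Their difference violates the maximum principle.

## Appendix A. Two auxiliary lemmas

**Lemma A.1.** *Let $b$ be bounded, with $\|b\|\le N$. Let $\Phi$ be a measurable functional of the path on $[t,T]$, with values in $[0,1]$, and let $A$ be an event depending on that path, with $\mathbb W_{t,x}(A)\ge a>0$. Then*
$$\Big|\int\Phi\,d\mathbb P_{t,x}-\int\Phi\,d\mathbb W_{t,x}\Big|\le\tfrac12H_T(t,x)^{1/2},\tag{A.1}$$
$$\mathbb P_{t,x}(A)\ge\exp\big(-(1+H_T(t,x))/a\big),\tag{A.2}$$
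$$\|H_T(t,\cdot)\|_{L^{n/2}}\le N^2(T-t).\tag{A.3}$$

*Proof.* By Girsanov's theorem, the relative entropy of $\mathbb W_{t,x}$ with respect to $\mathbb P_{t,x}$ on $[t,T]$ equals $\frac12H_T(t,x)$. So (A.1) is Pinsker's inequality. Restricting both measures to the partition $\{A,A^c\}$ does not increase the entropy. Hence
$$\tfrac12H_T(t,x)\ge\mathbb W_{t,x}(A)\log\frac1{\mathbb P_{t,x}(A)}-\log2,$$
which gives (A.2). Finally, (A.3) holds because $S_\tau$ is a contraction in $L^{n/2}$. ∎

The *cell* of a point of $\mathcal A$ is the set of points nearest to it. A union of consecutive cells is a slab, a half-space or $\mathbb R^n$, and is therefore convex.

**Lemma A.2.** *Let $\theta,\delta>0$ and $0<\eta<1$. Let $\mathcal A\subset[-e_1,e_1]$ be finite, with mutual distances greater than $2\eta$. Suppose that $\kappa$ is large enough, and then that $\varepsilon$ is small enough. Let $X$ be any weak solution of $dX=F_{\mathcal A}(X)\,dt+\varepsilon\,dW$. On $\{|X_0|\le2\}$, the following holds with probability at least $1-\delta$ given $\mathcal F_0$: for every union $U$ of consecutive cells containing $B_\eta(X_0)$, the point $X_\theta$ lies within $\eta$ of $\mathcal A\cap U$.*

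*Proof.* Let $Z_t=\int_0^te^{-\kappa(t-s)}\,dW_s$, and let $\sigma$ be the exit time from $B_4$. For $t\le\sigma$,
$$X_t-\varepsilon Z_t=e^{-\kappa t}X_0+\int_0^t\kappa e^{-\kappa(t-s)}\pi_{\mathcal A}(X_s)\,ds.$$
As long as $X$ stays in $U\cap B_4$, the right side is a convex combination of $X_0$ and points of $\mathcal A\cap U$. The balls of radius $\eta$ about all these points lie in $U$. So, on the event $\{\varepsilon\sup_{[0,\theta]}|Z|<\eta/2\}$, the path remains in $B_3$ and in the interior of every such $U$. For fixed $\kappa$, the probability of this event tends to $1$ as $\varepsilon\to0$.

Next, let $\phi=\operatorname{dist}(\cdot,\mathcal A)^2$. The function $\phi-|x|^2$ is concave, so $\Delta\phi\le2n$ in distributions. Also, $F_{\mathcal A}\cdot\nabla\phi=-2\kappa\phi$ a.e. in $B_4$. We apply Itô's formula to mollifications of $e^{2\kappa t}\phi$, and use that $X$ spends zero time on the boundaries of the cells. This gives
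$$\mathbb E\big[\phi(X_\theta)\,1_{\{\sigma>\theta\}}\ \big|\ \mathcal F_0\big]\le9e^{-2\kappa\theta}+\frac{n\varepsilon^2}{2\kappa}.$$
By Markov's inequality, $\operatorname{dist}(X_\theta,\mathcal A)\le\eta$ with probability close to $1$. Since $X_\theta$ lies in the interior of $U$, its nearest point in $\mathcal A$ belongs to $U$. ∎
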